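\documentclass{amsart}

\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage{microtype}
\usepackage{booktabs}
\usepackage[colorlinks,citecolor=black,linkcolor=black,urlcolor=black]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}

\numberwithin{table}{section}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\ip}[2]{\langle #1, #2 \rangle}
\newcommand{\T}{^{\mathsf{T}}}
\DeclareMathOperator{\tr}{tr}


\title[A one-sided orthoplex bound]{Optimality of subsets of Kerdock spherical codes via a one-sided orthoplex bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that for each $\varepsilon>0$ and all sufficiently large $n$, any $n^2+(3/2+\varepsilon)n$ unit vectors in $\R^n$ include two with inner product at least $1/\sqrt{n}$. It follows that when $n$ is a large power of $4$, the Kerdock spherical code remains optimal after any $(1/2-\varepsilon)n$ of its $n(n+2)$ points are deleted. This solves the spherical code problem for linearly many consecutive sizes in each of these dimensions. We also show that $(1/2+\varepsilon)n^2$ points already force an inner product of at least $1/\sqrt{n}-O(n^{-3/2})$, and that the constant $1/2$ in this statement is best possible. The proofs use no computer calculations. A rank argument produces many nearly antipodal pairs of points, and a rigidity argument shows that these pairs are exactly antipodal.
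\end{abstract}

\maketitle

\section{Introduction}

How far apart can $N$ points on the unit sphere $S^{n-1} \subseteq \R^n$ be kept? The answer is measured by
\[
\alpha(n,N) = \min_{\substack{\cC \subseteq S^{n-1}\\ |\cC|=N}} \ \max_{\substack{x,y \in \cC\\ x \ne y}} \ip{x}{y},
\]
and a set $\cC$ that attains the minimum is called an \emph{optimal spherical code}.

Rankin \cite{R55} determined $\alpha(n,N)$ for $N \le 2n$. His solution has a plateau: at most $n+1$ vectors in $\R^n$ can have pairwise negative inner products, and so $\alpha(n,N)=0$ whenever $n+2 \le N \le 2n$. In other words, the cross polytope stays optimal when up to $n-2$ of its vertices are removed.

Beyond $2n$ points, exact values are scarce. In high dimensions they have come from the linear programming bound \cite{DGS77,L92} or the three-point semidefinite programming bound \cite{BV08}, in cases where the bound equals the size of a known code. Cohn, de Laat, and Leijenhorst \cite{CdLL24} tabulate the earlier cases and add seven more. Four of the seven are the Kerdock spherical codes in dimensions $16$, $64$, $256$, and $1024$, for which their Theorem~1.1 gives
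\[
\alpha(n,n(n+2)) = 1/\sqrt{n}.
\]
Each of these dimensions is handled by its own computer calculation.

In this paper we show that in high dimensions the Kerdock spherical code lies on a second plateau, whose length is again at least linear in the dimension. The underlying bound holds in every large dimension.

\begin{theorem} \label{theorem:main}
For each $\varepsilon>0$ there is an $n_0$ such that
\[
\alpha(n,N) \ge \frac{1}{\sqrt{n}} \qquad \text{whenever $n \ge n_0$ and $N \ge n^2+(3/2+\varepsilon)n$.}
\]
Moreover, for such $n$ and $N$, every $N$-point code in $S^{n-1}$ with maximal inner product $1/\sqrt{n}$ contains at least $N-n(n+2)/2-\varepsilon n$ pairs of antipodal points.
\end{theorem}

\subsection{Kerdock codes and their subsets} \label{subsec:kerdock}

Let $n=4^k$. The \emph{Kerdock spherical code} in $\R^n$ consists of the $2n$ signed coordinate vectors and $n^2$ vectors with all coordinates $\pm 1/\sqrt{n}$, whose signs are given by the words of the binary Kerdock code \cite{K72}. It is \emph{antipodal} (closed under negation), and the inner products between its distinct points are $-1$, $0$, and $\pm 1/\sqrt{n}$; see \cite{CCKS97,L82}. Theorem~\ref{theorem:main} therefore has the following consequence.

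\begin{corollary} \label{cor:kerdock}
Let $\varepsilon>0$, and let $n$ be a sufficiently large power of $4$. Every code obtained by deleting at most $(1/2-\varepsilon)n$ points from the Kerdock spherical code in $\R^n$ is an optimal spherical code.
\end{corollary}

Once a point has been deleted, the code no longer has the greatest possible size for its minimal angle. Its optimality thus cannot come from a sharp bound on that size, which is how the proofs in \cite{CdLL24} proceed.

For antipodal codes, a stronger form of Theorem~\ref{theorem:main} is well known. The \emph{orthoplex bound} of Conway, Hardin, and Sloane \cite{CHS96} says that among more than $n(n+1)/2$ lines through the origin in $\R^n$, some two meet at an angle with cosine at least $1/\sqrt{n}$. Cohn and Woo \cite{CW12} discuss its use in showing that an antipodal code can stay optimal among antipodal codes after a deletion. The orthoplex bound needs control of $|\ip{x}{y}|$, while a general code controls $\ip{x}{y}$ only from above. Theorem~\ref{theorem:main} removes the assumption of antipodality at a cost of $(1/2+\varepsilon)n$ points.

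\subsection{A threshold at half the Kerdock code}

If a small error in the inner product is allowed, then many more points can be deleted.

\begin{theorem} \label{theorem:half}
For each $\varepsilon>0$ there is an $n_0$ such that
\[
\alpha(n,N)^2 \ge \frac{1}{n} - \frac{1+\varepsilon}{N-n^2/2} \qquad \text{whenever $n \ge n_0$ and $N \ge (1/2+\varepsilon)n^2$.}
\]
In particular, $\alpha(n,N) \ge 1/\sqrt{n} - O_\varepsilon(n^{-3/2})$ in this range.
\end{theorem}

The right side is essentially the Welch bound \cite{W74} for $N-n^2/2$ lines. The range of $N$ cannot be extended down to $n^2/2$. Indeed, for $n=4^k$, take the $n^2/2$ points of the Kerdock spherical code whose first coordinate is $1/\sqrt{n}$, set that coordinate to zero, and rescale. The result, which comes from the shortened Kerdock code, has maximal inner product
\[
\frac{1/\sqrt{n}-1/n}{1-1/n} = \frac{1}{\sqrt{n}+1} = \frac{1}{\sqrt{n}} - \frac{1+o(1)}{n}.
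\]
Table~\ref{table:summary} collects these statements.

\begin{table}
\caption{The optimal cosine $\alpha(n,N)$ when $n$ is a large power of $4$ and $\varepsilon>0$ is fixed.}
\label{table:summary}
\begin{tabular}{lll}
\toprule
Number of points & $\alpha(n,N)$ & Reference\\
\midrule
$n+2 \le N \le 2n$ & $0$ & \cite{R55}\\
$N \le n^2/2$ & at most $1/(\sqrt{n}+1)$ & shortening\\
$(1/2+\varepsilon)n^2 \le N \le n^2+2n$ & $1/\sqrt{n}-O_\varepsilon(n^{-3/2})$ & Theorem~\ref{theorem:half}\\
$n^2+(3/2+\varepsilon)n \le N \le n^2+2n$ & $1/\sqrt{n}$ & Corollary~\ref{cor:kerdock}\\
\bottomrule
\end{tabular}
\end{table}

\subsection{Methods}

We start from the cubic polynomial in Levenshtein's bound \cite{L92}. At the inner product $1/\sqrt{n}$ its constant Gegenbauer coefficient vanishes, so it gives no linear programming bound. However, it still turns a code into a positive semidefinite matrix with nonpositive entries off the diagonal. We study this matrix with the Perron-Frobenius theorem, as in the classical treatment of Coxeter diagrams, together with the embedding of lines into traceless symmetric matrices from \cite{CHS96}.

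Two other ideas come from earlier work. Using positive semidefiniteness to limit very negative inner products appears in the work of Pfender \cite{P07} and of Balla, Dr\"axler, Keevash, and Sudakov \cite{BDKS18}. Balla \cite{Ba23} combined such an estimate with the inequality between rank, trace, and Frobenius norm to study codes with slightly more than $2n$ points, and our Section~\ref{sec:counting} follows a similar plan one degree higher. The step that yields an exact answer is the rigidity result in Section~\ref{sec:rigidity}.

\subsection{Organization of the paper}

Section~\ref{sec:kernel} sets up the basic inequalities. In Section~\ref{sec:counting} we count nearly antipodal pairs and deduce Theorem~\ref{theorem:half}. In Section~\ref{sec:rigidity} we show that sufficiently many such pairs must all be exactly antipodal, and we prove Theorem~\ref{theorem:main}. Section~\ref{sec:open} describes what remains open.

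\section{The cubic kernel} \label{sec:kernel}

Throughout the paper, $s=1/\sqrt{n}$, and $\cC \subseteq S^{n-1}$ is a finite set with $\ip{x}{y} \le s$ for all distinct $x,y \in \cC$. The dimension $n$ is always large in terms of the other parameters (such as $\varepsilon$, $\lambda$, and $\gamma$). The notations $O(\cdot)$ and $o(\cdot)$ may depend on those parameters, but not on $\cC$, and we write $a \lesssim b$ if $a \le Cb$ for an \emph{absolute} constant $C$. For matrices and tensors, $\|\cdot\|$ is the Euclidean (Frobenius) norm, and $\|\cdot\|_{\mathrm{op}}$ is the operator norm.

The traceless symmetric $n \times n$ matrices form a space of dimension
\[
D = n(n+1)/2-1.
\]
Let $\pi$ be the orthogonal projection of $(\R^n)^{\otimes 3}$ onto the traceless symmetric tensors. For $x \in S^{n-1}$, set $Q_x = xx\T - I/n$ and $R_x = \pi(x^{\otimes 3})$. If $t=\ip{x}{y}$, then
\[
\ip{Q_x}{Q_y} = t^2-s^2 \quad\text{and}\quad \ip{R_x}{R_y} = t^3 - \frac{3t}{n+2},
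\]
which are the monic Gegenbauer polynomials of degrees $2$ and $3$. Hence for every real $a$,
\begin{equation} \label{eq:expansion}
(t+a)^2(t-a) = \ip{R_x}{R_y} + a\ip{Q_x}{Q_y} + \Big(\frac{3}{n+2}-a^2\Big)t + a(s^2-a^2).
\end{equation}
We mostly use $a=s$, and we set
\[
K(t) = (t+s)^2(t-s), \qquad H(t)=-K(t), \qquad \kappa = \frac{3}{n+2}-s^2 = \frac{2(n-1)}{n(n+2)}.
\]
Note that $H(t) \ge 0$ for $t \le s$, and that
\begin{equation} \label{eq:square}
(t^2-s^2)^2 = (s-t)H(t).
\end{equation}

\subsection{Clusters}

A \emph{cluster} is a subset of $\cC$ with one or two elements. For a cluster $i$, let $v_i$, $Q_i$, and $R_i$ be the averages of $x$, $Q_x$, and $R_x$ over $x \in i$, and let $\delta_i = |v_i|^2$. Thus $\delta_i=1$ for a singleton. For a pair $i=\{x,x'\}$ we have $\ip{x}{x'}=2\delta_i-1$, so $\delta_i$ measures how far the pair is from being antipodal.

Given a family of disjoint clusters, let $K_{ij}$ be the average of $K(\ip{x}{y})$ over $x \in i$ and $y \in j$. By \eqref{eq:expansion},
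\begin{equation} \label{eq:gram}
K_{ij} = \ip{R_i}{R_j} + s\ip{Q_i}{Q_j} + \kappa\ip{v_i}{v_j},
\end{equation}
so the matrix $\mathbf{K}=(K_{ij})$ is positive semidefinite. Its diagonal is positive, because $Q_i \ne 0$. Set $H_{ij}=-K_{ij} \ge 0$ for $i \ne j$, and $H_{ii}=0$. Expanding $K(t)=t^3+st^2-s^2t-s^3$ and using $1+t^3 \le 3(1+t)$ on $[-1,1]$ gives
\begin{equation} \label{eq:diagonal}
K_{ii} \le s+3\delta_i
\end{equation}
for pairs, and this inequality is clear for singletons.

\begin{lemma} \label{lemma:pf}
For every family of disjoint clusters and all real $a_i$ and $b_i$,
\begin{align}
\sum_{i,j} a_ib_jH_{ij} &\le \Big(\sum_i a_i^2K_{ii}\Big)^{1/2}\Big(\sum_j b_j^2K_{jj}\Big)^{1/2}, \label{eq:pf}\\
\sum_{i,j} a_ia_jK_{ij} &\le 2\sum_i a_i^2K_{ii}. \label{eq:bessel}
\end{align}
Furthermore, for all $z \in \R^n$,
\begin{equation} \label{eq:frame}
\sum_{y \in \cC} \ip{z}{y}^2 \le (1+s)(n+2)|z|^2,
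\end{equation}
and $|\cC| \le (1+s)n(n+2)$.
\end{lemma}

\begin{proof}
The symmetric matrix $M$ with entries $H_{ij}/\sqrt{K_{ii}K_{jj}}$ is entrywise nonnegative, and $I-M$ is positive semidefinite. By the Perron-Frobenius theorem, $\|M\|_{\mathrm{op}}$ is the largest eigenvalue of $M$, so $\|M\|_{\mathrm{op}} \le 1$. This proves \eqref{eq:pf} and \eqref{eq:bessel}.

Now partition $\cC$ into singletons. By \eqref{eq:gram} and \eqref{eq:bessel}, the Gram matrix of $\cC$ has operator norm at most $2K(1)/\kappa = (1+s)(n+2)$, which is equivalent to \eqref{eq:frame}. Summing \eqref{eq:frame} over an orthonormal basis bounds $|\cC|$.
\end{proof}

For distinct clusters $i$ and $j$ in the family, let
\[
e_{ij} = \sum_{x \in i}\sum_{y \in j} \ip{Q_x}{Q_y}^2.
\]
There are at most four numbers $s-\ip{x}{y}$ with $x \in i$ and $y \in j$. They are nonnegative and have average $s-\ip{v_i}{v_j}$. Together with \eqref{eq:square}, this shows that
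\begin{equation} \label{eq:eij}
s-\ip{x}{y} \le 4\big(s-\ip{v_i}{v_j}\big) \quad\text{and}\quad e_{ij} \le 16\big(s-\ip{v_i}{v_j}\big)H_{ij}.
\end{equation}

\subsection{A pair and a third point}

We will apply the next lemma to a pair $i=\{x,x'\}$ and another point $y \in \cC$, with $t=\ip{x}{y}$ and $t'=\ip{x'}{y}$. In that case $r=2\ip{v_i}{y}$.

\begin{lemma} \label{lemma:scalar}
Let $t,t' \le s$, and set $r=t+t'$ and $h=H(t)+H(t')$.
\begin{enumerate}
\item If $|r| \le s$, then $h \ge sr^2/2$.
\item If $0<\theta \le 1$, then $|r|h \le \theta sh + 54\theta^{-3}r^4$.
\item We have $-tH(t)-t'H(t') \le |r|h + 2s^2r^2 + 3s|r|^3 + r^4$.
\end{enumerate}
\end{lemma}

\begin{proof}
By homogeneity we may take $s=1$.

For (1), let $d$ and $d'$ be the distances from $t$ and $t'$ to $\{\pm1\}$. Then $H(t) \ge d^2$, because $H(t) \ge (1+t)^2$ for $t \le 0$ and $H(t) \ge 1-t$ for $0 \le t \le 1$. Likewise $H(t') \ge d'^2$. The distance from $r$ to $\{0,\pm2\}$ is $|r|$, so $d+d' \ge |r|$ and $h \ge r^2/2$.

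For (2), we may assume $|r|>\theta$. Both $t$ and $t'$ lie in $[r-1,1]$, and so $h \le 2(2+|r|)^3 \le 54\theta^{-3}|r|^3$.

For (3), assume $t \ge t'$. If $t<0$, then $|t|,|t'| \le |r|$, and the left side is at most $|r|h$. Otherwise $0 \le t \le 1$. Substituting $t'=r-t$ turns the left side into
\[
-2t^2(1-t^2) + (1-t)(4t^2+t-1)r + (6t^2-3t-1)r^2 + (1-4t)r^3 + r^4.
\]
On $[0,1]$ we have $|4t^2+t-1| \le (1+t)^2$, so the second term is at most $|r|H(t)$. We also have $6t^2-3t-1 \le 2$ and $|1-4t| \le 3$, which completes the proof.
\end{proof}

\subsection{Nearly antipodal pairs}

Call a pair $i$ \emph{$\lambda$-straight} if $\delta_i \le \lambda s$. For pairs $i$ and $j$, let
\begin{equation} \label{eq:cij}
c_{ij} = \frac12\sum_{y \in j}\ip{v_i}{y}^2 = \ip{v_iv_i\T}{Q_j} + \frac{\delta_i}{n}.
\end{equation}

\begin{lemma} \label{lemma:straight}
Fix $\lambda \ge 1$, and consider a family of disjoint $\lambda$-straight pairs with union $Y$.
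\begin{enumerate}
\item The matrix $G$ with entries $G_{ij}=\ip{Q_i}{Q_j}$ has operator norm $O(1)$, and the matrix $(H_{ij})$ has operator norm $O(s)$.
\item For each $i$, both $\sum_j c_{ij}^2$ and $\sum_{y \in Y}\ip{v_i}{y}^4$ are $O(\delta_i^2)$.
\item For $i \ne j$, we have $H_{ij} \ge s(c_{ij}-8nc_{ij}^2)$.
\item We have $\sum_i\delta_i = O(n)$ and $\sum_i\delta_i^2=O(\sqrt{n})$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $L$ be the number of pairs, so $L \le n^2$ by Lemma~\ref{lemma:pf}. By \eqref{eq:diagonal}, $K_{ii}=O(s)$. Part (1) now follows from \eqref{eq:pf} and \eqref{eq:bessel}, since $\mathbf{K}-sG$ is positive semidefinite.

By (1), every matrix $A$ satisfies $\sum_j\ip{A}{Q_j}^2 = O(\|A\|^2)$. Taking $A=v_iv_i\T$ and using \eqref{eq:cij} gives $\sum_j c_{ij}^2=O(\delta_i^2)$. The rest of (2) follows from $\sum_{y \in j}\ip{v_i}{y}^4 \le 4c_{ij}^2$.

For (3), let $i=\{x,x'\}$ and $y \in j$. Then
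\[
H(\ip{x}{y})+H(\ip{x'}{y}) \ge 2s\big(\ip{v_i}{y}^2-4n\ip{v_i}{y}^4\big).
\]
Indeed, this follows from Lemma~\ref{lemma:scalar}(1) if $|\ip{v_i}{y}| \le s/2$, and otherwise the right side is negative. Now sum over $y \in j$ and divide by $4$.

For (4), let $Z=\sum_{i,j}c_{ij}$. We have $c_{ii}=\delta_i^2$ and $n\delta_i^2 \le \lambda^2$, so the first three parts give
\[
Z \le \sum_i\delta_i^2 + \frac1s\sum_{i,j}H_{ij} + 8n\sum_{i,j}c_{ij}^2 = O(L).
\]
The matrix $V=\sum_iv_iv_i\T$ satisfies $\|V\|^2=\sum_{i,j}\ip{v_i}{v_j}^2 \le Z$ by convexity, and $\|\sum_jQ_j\|^2=O(L)$ by (1). Summing \eqref{eq:cij} therefore yields
\[
\frac{L}{n}\sum_i\delta_i = Z - \Big\langle V,\sum_jQ_j\Big\rangle = O(L).
\]
Thus $\sum_i\delta_i=O(n)$, and $\sum_i\delta_i^2 \le \lambda s\sum_i\delta_i=O(\sqrt{n})$.
\end{proof}

\section{Counting nearly antipodal pairs} \label{sec:counting}

The Kerdock spherical code occupies $n(n+2)/2$ lines through the origin. The following proposition says that $\cC$ cannot occupy many more, provided that each nearly antipodal pair is counted as one line.

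\begin{proposition} \label{prop:count}
For each $\varepsilon>0$ there is a $\lambda \ge 1$ with the following property for all sufficiently large $n$. The $\lambda$-straight pairs in $\cC$ are disjoint, and if there are $L$ of them and $B=|\cC|-2L$ other points, then
\[
L+B \le \frac{n(n+2)}{2} + \varepsilon(B+n).
\]
\end{proposition}

The proof takes up the next four subsections. We show that the matrices $Q_x$ of the $B$ other points span a subspace of dimension nearly $B$ that is almost orthogonal to the straight pairs. We then apply a rank bound to the straight pairs in the dimensions that remain.

\subsection{Choosing the clusters}

Let $\eta_0 \in (0,1/20]$ be a small constant, to be chosen in terms of $\varepsilon$ at the end. Set $\eta_{m+1}=\eta_m^{12}$ for $m \ge 0$, and let $q=\lceil 1/\eta_0\rceil$ and $\lambda=1/\eta_q$. We assume $\lambda s<\eta_q$, and we abbreviate $\lambda$-straight to \emph{straight}.

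The pairs with $\delta_i \le \eta_0$ are disjoint, because $\ip{x}{y},\ip{x}{z} \le -0.9$ implies $\ip{y}{z} \ge 2(0.9)^2-1>s$. Hence for some $m$ with $0 \le m<q$, the pairs with $\eta_{m+1}<\delta_i \le \eta_m$ contain at most $\eta_0B$ points. Discard these points, and set
\[
\eta=\eta_m \quad\text{and}\quad \tau=\eta^4, \qquad\text{so that}\qquad 1/\lambda \le \eta_{m+1}=\tau^3.
\]
Partition the remaining points outside the straight pairs into the pairs with $\lambda s<\delta_i \le \tau^3$ and singletons. We call these clusters \emph{loose}. They contain at least $(1-\eta_0)B$ points, and any two loose singletons have inner product greater than $-1+2\eta$. For loose clusters $i$ and $j$,
\begin{equation} \label{eq:loose}
K_{ii} \le 4\delta_i \quad\text{and}\quad s \le \tau^3\sqrt{\delta_i\delta_j}.
\end{equation}

Call two loose clusters \emph{adjacent} if $\ip{v_i}{v_j}<-\tau\sqrt{\delta_i\delta_j}$. Since $\ip{v_i}{v_j} \le s$ for $i \ne j$, the unit vectors $v_i/|v_i|$ have pairwise inner products at most $\tau^3$. If a cluster has $d$ neighbors, then the sum of their unit vectors has squared length at least $d^2\tau^2$ and at most $d+d^2\tau^3$. Thus every loose cluster has at most $2/\tau^2$ neighbors.

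\subsection{The span of the loose clusters}

Assign the unit vector $Q_x/\|Q_x\|$ to each loose singleton $\{x\}$, and the two orthonormal vectors $(Q_x \pm Q_{x'})/\|Q_x \pm Q_{x'}\|$ to each loose pair $i=\{x,x'\}$. Here $\|Q_x+Q_{x'}\| \ge 1$ and $\|Q_x-Q_{x'}\|^2=8\delta_i(1-\delta_i)$. In all cases, then, a vector assigned to $i$ is a linear combination of the $Q_x$ with $x \in i$, with coefficients of absolute value $\lesssim \delta_i^{-1/2}$.

Let $\Gamma$ be the Gram matrix of all the assigned vectors. Let $A$ be the matrix of the same size with entry $\ip{x}{y}^2$ for adjacent singletons $\{x\}$ and $\{y\}$, and with all other entries zero. We claim that
\begin{equation} \label{eq:error}
\|\Gamma-I-A\|^2 \lesssim \tau B.
\end{equation}
The squares of the entries of $\Gamma$ between distinct clusters $i$ and $j$ have sum $\lesssim e_{ij}/(\delta_i\delta_j)$. For the nonadjacent clusters, \eqref{eq:eij}, \eqref{eq:loose}, and \eqref{eq:pf} give
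\[
\sum_{\substack{i \ne j\\ \text{nonadjacent}}}\frac{e_{ij}}{\delta_i\delta_j}
\le 32\tau\sum_{i,j}\frac{H_{ij}}{\sqrt{\delta_i\delta_j}}
\le 32\tau\sum_i\frac{K_{ii}}{\delta_i} \lesssim \tau B.
\]
Next, suppose $i$ and $j$ are adjacent and at least one is a pair. By \eqref{eq:eij} and \eqref{eq:loose}, $|\ip{x}{y}| \lesssim \sqrt{\delta_i\delta_j}$ for $x \in i$ and $y \in j$. Therefore $e_{ij}/(\delta_i\delta_j) \lesssim \delta_i\delta_j \le \tau^3$, and there are at most $2B/\tau^2$ such terms. Finally, for adjacent singletons the entry of $\Gamma-A$ has absolute value at most $2s^2$, and these entries contribute $o(B)$. This proves \eqref{eq:error}.

We now show that few eigenvalues of $A$ are near or below $-1$. Let $M$ be the entrywise square root of $A$, so that $0 \le A \le (1-2\eta)M$ entrywise. If $X$ is a set of loose singletons and $(w_x)_{x \in X}$ is a unit vector with nonnegative entries, then
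\[
0 \le \Big|\sum_{x \in X}w_xx\Big|^2 \le 1+s|X|-\sum_{x,y \in X}w_xw_yM_{xy}.
\]
Thus the principal submatrix of $M$ indexed by $X$ has operator norm at most $1+s|X|$. Fix an integer $\ell$ with
\[
2\Big(\frac{1-2\eta}{1-\eta}\Big)^{2\ell} \le \eta.
\]
The entry $(M^{2\ell})_{xx}$ depends only on the submatrix indexed by the singletons within distance $\ell$ of $x$ in the adjacency graph. The number of these singletons is bounded independently of $n$, so $(M^{2\ell})_{xx} \le 2$ for large $n$. It follows that $\tr A^{2\ell} \le 2(1-2\eta)^{2\ell}B$, and hence at most $\eta B$ eigenvalues of $I+A$ are less than $\eta$.

By \eqref{eq:error}, the number of eigenvalues of $\Gamma-I-A$ less than $-\eta/2$ is $\lesssim \tau B/\eta^2 = \eta^2B$. By the min-max principle, the number $b$ of eigenvalues of $\Gamma$ that are at least $\eta/2$ therefore satisfies
\begin{equation} \label{eq:b}
B-b \lesssim \eta_0B.
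\end{equation}
The operator $\sum_f f \otimes f$ on traceless symmetric matrices, where $f$ runs over the assigned vectors, has the same nonzero eigenvalues as $\Gamma$. Thus there is an orthogonal projection $\Pi$ of rank $b$ with
\begin{equation} \label{eq:Pi}
\Pi \preceq \frac{2}{\eta}\sum_f f \otimes f.
\end{equation}

\subsection{Loose clusters against straight pairs}

Let $Y$ be the union of the straight pairs, let $\Delta$ be the sum of $\delta_j$ over these pairs, and let
\[
F=\sum_{y \in Y}Q_y \otimes Q_y,
\]
again as an operator on traceless symmetric matrices. We have $L \le (1/2+o(1))n^2$ by Lemma~\ref{lemma:pf} and $\Delta=O(n)$ by Lemma~\ref{lemma:straight}. Thus \eqref{eq:diagonal} gives
\begin{equation} \label{eq:budget}
\sum_{j \text{ straight}}K_{jj} \le \big(1/2+o(1)\big)n^{3/2}
\quad\text{and}\quad
\sum_{j \text{ straight}}\delta_jK_{jj}=O(\sqrt{n}).
\end{equation}
By \eqref{eq:Pi} and \eqref{eq:eij},
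\[
\tr(F\Pi) \lesssim \frac1\eta\sum_{\substack{i \text{ loose}\\ j \text{ straight}}}\frac{e_{ij}}{\delta_i}
\lesssim \frac1\eta\sum_{\substack{i \text{ loose}\\ j \text{ straight}}}\bigg(\frac{s}{\delta_i}+\sqrt{\frac{\delta_j}{\delta_i}}\,\bigg)H_{ij}.
\]
We apply \eqref{eq:pf} to each of the two terms, using the family of all loose clusters and straight pairs. The loose clusters satisfy $\sum_i(s/\delta_i)^2K_{ii} \le 4sB/\lambda$ and $\sum_iK_{ii}/\delta_i \le 4B$. Together with \eqref{eq:budget} and $\lambda^{-1/2} \le \eta^6$, this gives
\begin{equation} \label{eq:cross}
\tr(F\Pi) \lesssim \frac1\eta\Big(\sqrt{Bn/\lambda}+o\big(\sqrt{Bn}\big)\Big) \lesssim \eta_0(B+n).
\end{equation}

\subsection{The rank bound}

From here on, $i$ and $j$ denote straight pairs. Let $\mu=2(1-s^2)$, so that $\tr F=\mu L$. In the sum $\|F\|^2=\sum_{x,y \in Y}\ip{Q_x}{Q_y}^2$, the four terms with $x,y \in i$ contribute
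\[
2(1-s^2)^2+2\big((1-2\delta_i)^2-s^2\big)^2 = \mu^2-(16+o(1))\delta_i.
\]
If we set $\Phi=\sum_{i \ne j}e_{ij}$, then
\[
\|F-\mu I\|^2 = \Phi-\mu^2(L-D)-16\Delta+o(n).
\]
On the other hand, $\|F-\mu I\|^2 \ge \|(F-\mu I)\Pi\|^2 \ge \mu^2b-2\mu\tr(F\Pi)$. Therefore
\begin{equation} \label{eq:rank}
\mu^2(L+b-D) \le \Phi-16\Delta+4\tr(F\Pi)+o(n).
\end{equation}

It remains to bound $\Phi$. For a straight pair $i$ and $y \in Y \setminus i$, define $r$ and $h$ as in Lemma~\ref{lemma:scalar}. By \eqref{eq:square} and Lemma~\ref{lemma:scalar}(3),
\[
\Phi \le \sum_{i,y}\big(sh+2s^2r^2+r^4+3s|r|^3+|r|h\big).
\]
For the first three terms we have
\begin{align*}
\sum_{i,y}sh &= 4s\sum_{i,j}H_{ij} \le 2n+o(n) && \text{by \eqref{eq:pf} and \eqref{eq:budget},}\\
\sum_{i,y}2s^2r^2 &\le 8\Delta+o(n) && \text{by \eqref{eq:frame}, and}\\
\sum_{i,y}r^4 &= O(\sqrt{n}) && \text{by Lemma~\ref{lemma:straight}.}
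\end{align*}
The fourth term then sums to $O(n^{3/4})$ by the Cauchy-Schwarz inequality, and the fifth sums to $O(n^{7/8})$ by Lemma~\ref{lemma:scalar}(2) with $\theta=n^{-1/8}$. Hence
\[
\Phi \le 2n+8\Delta+o(n).
\]
The term $8\Delta$ is absorbed by the term $-16\Delta$ in \eqref{eq:rank}. Since $\mu^2=4-o(1)$, it follows from \eqref{eq:b} and \eqref{eq:cross} that
\[
L+B-D-n/2 \lesssim \eta_0(B+n).
\]
The implied constant is absolute, and $D+n/2<n(n+2)/2$. Taking $\eta_0$ small enough in terms of $\varepsilon$ proves Proposition~\ref{prop:count}. \qed

\subsection{Proof of Theorem~\ref{theorem:half}}

Let $\cC$ be an optimal code with $N \ge (1/2+\varepsilon)n^2$ points and maximal inner product $\alpha$. We may assume $\alpha<s$, and then $N \le 2n^2$. Apply Proposition~\ref{prop:count} with a smaller constant $\varepsilon'$ in place of $\varepsilon$. It gives
\[
L = N-(L+B) \ge N-n^2/2-4\varepsilon'n^2 \ge (1-4\varepsilon'/\varepsilon)(N-n^2/2).
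\]
We choose $\varepsilon'$ so that $1-4\varepsilon'/\varepsilon>1/(1+\varepsilon)$.

Let $a=\max(\alpha,s/2)$, and sum \eqref{eq:expansion} over all $x$ and $y$ in the straight pairs. The right side sums to at least $4L^2a(s^2-a^2)$. On the left, points in different pairs contribute nonpositive terms, and the pair $i$ contributes at most $4(a+3\delta_i)$ by the calculation that gave \eqref{eq:diagonal}. Since $\sum_i\delta_i=O(n)=o(aL)$, we obtain
\[
s^2-a^2 \le \frac{1+o(1)}{L} \le \frac{1+\varepsilon}{N-n^2/2}.
\]
This rules out $a=s/2$, so $a=\alpha$ and the theorem follows. \qed

\section{Rigidity} \label{sec:rigidity}

Proposition~\ref{prop:count} does not yet let us apply the orthoplex bound, because moving a straight pair into antipodal position could increase some inner products. We now show that there is nothing to move.

\begin{proposition} \label{prop:rigid}
Fix $\lambda \ge 1$ and $\gamma>0$, and let $n$ be sufficiently large. If $\cC$ contains $L \ge D+\gamma n$ disjoint $\lambda$-straight pairs, then each of these pairs is antipodal.
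\end{proposition}

Rankin's argument takes a linear dependence among vectors with nonpositive inner products and replaces each coefficient by its absolute value. We do the same to a whole space of dependences among the $Q_i$ at once, and we keep track of how much the quadratic form $\mathbf{K}$ decreases. Unless the pairs are antipodal, it decreases by more than its original value. In the next three subsections, $i$ and $j$ run over the given $L$ pairs.

\subsection{A space of dependences}

Let $\varphi_i=\sum_{j \ne i}G_{ij}^2$. In the notation of Lemma~\ref{lemma:scalar}, both $s-t$ and $s-t'$ are at most $2s+|r|$. Using \eqref{eq:square}, Lemma~\ref{lemma:scalar}(2) with $\theta=1$, and Lemma~\ref{lemma:straight}(2), we find that
\[
\varphi_i \le \sum_{j \ne i}e_{ij} \le \sum_{j \ne i}\sum_{y \in j}(3sh+54r^4) = 12s\sum_jH_{ij}+O(1/n).
\]
By Lemma~\ref{lemma:straight}(1), $\sum_i\big(\sum_jH_{ij}\big)^2=O(s^2L)=O(n)$. Therefore
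\begin{equation} \label{eq:phi}
\sum_i\varphi_i^2=O(1).
\end{equation}

Next, define $g_i \in \R^n \oplus (\R^n)^{\otimes3}$ by $g_i=\delta_i^{-1/2}(sv_i,v_i^{\otimes3})$ if $\delta_i>0$, and $g_i=0$ otherwise. Then $|g_i|^2 \le s^2+\delta_i^2=O(1/n)$, so the operator $\sum_ig_i \otimes g_i$ has trace $O(n)$. Its eigenvectors with eigenvalue greater than $n^{1/8}$ thus span a subspace $U$ of dimension $O(n^{7/8})$.

Let $W$ be the space of all $w \in \R^L$ such that
\begin{enumerate}
\item $\sum_iw_iQ_i=0$,
\item $w_i=0$ whenever $\varphi_i>n^{-3/8}$, and
\item $\sum_iw_i\sqrt{\delta_i}\,g_i$ is orthogonal to $U$.
\end{enumerate}
By \eqref{eq:phi}, the second condition involves $O(n^{3/4})$ indices. Hence
\begin{equation} \label{eq:dimW}
\dim W \ge L-D-O(n^{7/8}) \ge \gamma n/2.
\end{equation}

We claim that every $w \in W$ satisfies
\begin{equation} \label{eq:small}
w\T\mathbf{K}w = O\Big(n^{1/8}\sum_iw_i^2\delta_i\Big).
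\end{equation}
By \eqref{eq:gram} and the first condition,
\[
w\T\mathbf{K}w=\Big\|\sum_iw_iR_i\Big\|^2+\kappa\Big|\sum_iw_iv_i\Big|^2.
\]
Write the pair $i$ as $\{v_i \pm u_i\}$. Then $Q_i=u_iu_i\T+v_iv_i\T-I/n$. The projection $\pi$ is unchanged by permuting the tensor factors and annihilates $I \otimes v_i$, so
\[
R_i=\pi\big(3u_i \otimes u_i \otimes v_i+v_i^{\otimes3}\big)=\pi\big(3Q_i \otimes v_i-2v_i^{\otimes3}\big).
\]
Treating each coordinate of $v_i$ separately shows that
\[
\Big\|\sum_iw_iQ_i \otimes v_i\Big\|^2 \le \|G\|_{\mathrm{op}}\sum_iw_i^2\delta_i.
\]
Finally, let $z=\sum_iw_i\sqrt{\delta_i}\,g_i$. Since $z$ is orthogonal to $U$,
\[
|z|^2=\sum_iw_i\sqrt{\delta_i}\,\ip{g_i}{z} \le \Big(\sum_iw_i^2\delta_i\Big)^{1/2}n^{1/16}|z|.
\]
In other words,
\[
s^2\Big|\sum_iw_iv_i\Big|^2+\Big\|\sum_iw_iv_i^{\otimes3}\Big\|^2 \le n^{1/8}\sum_iw_i^2\delta_i.
\]
Because $\kappa \le 2s^2$ and $\|G\|_{\mathrm{op}}=O(1)$, these estimates prove \eqref{eq:small}.

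\subsection{Taking absolute values}

Let $P$ be the matrix of the orthogonal projection of $\R^L$ onto $W$, and let $p_i=\sqrt{P_{ii}}$. Equivalently, $p_i$ is the maximum of $|w_i|$ over unit vectors $w \in W$. For such a vector, $Gw=0$, and so $G_{ii}|w_i| \le \sqrt{\varphi_i}$. Since $G_{ii} \ge 1/2$, it follows that $p_i^2 \le 4\varphi_i$. By \eqref{eq:phi} and the second condition defining $W$,
\begin{equation} \label{eq:pbounds}
\sum_ip_i^4=O(1) \quad\text{and}\quad \max_ip_i=O(n^{-3/16}).
\end{equation}
H\"older's inequality gives $\dim W=\sum_ip_i^2 \le \big(\sum_ip_i\big)^{2/3}\big(\sum_ip_i^4\big)^{1/3}$. By \eqref{eq:dimW}, there is therefore a constant $c>0$, depending only on $\lambda$ and $\gamma$, such that
\begin{equation} \label{eq:spread}
\sum_ip_i \ge cn^{3/2}.
\end{equation}

Summing \eqref{eq:small} over an orthonormal basis of $W$ gives $\tr(P\mathbf{K})=O\big(n^{1/8}\sum_ip_i^2\delta_i\big)$. We use this in two ways. The bound on $\max_ip_i$ gives the first estimate below, and the Cauchy-Schwarz inequality with \eqref{eq:pbounds} and Lemma~\ref{lemma:straight}(4) gives the second:
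\begin{equation} \label{eq:upper}
\tr(P\mathbf{K})=O\Big(n^{-1/16}\sum_ip_i\delta_i\Big) \quad\text{and}\quad \tr(P\mathbf{K})=O(n^{3/8}).
\end{equation}

The matrices $P$ and $pp\T$ have the same diagonal, so
\begin{equation} \label{eq:kato}
\tr(P\mathbf{K})=p\T\mathbf{K}p+\sum_{i,j}H_{ij}(p_ip_j-P_{ij}).
\end{equation}
Every term on the right is nonnegative, since $P_{ij} \le p_ip_j$. In particular, \eqref{eq:gram} shows that $s\|\sum_jp_jQ_j\|^2 \le p\T\mathbf{K}p=O(n^{3/8})$, and hence
\begin{equation} \label{eq:isotropic}
\Big\|\sum_jp_jQ_j\Big\|=O(n^{7/16}).
\end{equation}

\subsection{Proof of Proposition~\ref{prop:rigid}}

For each $i$, let $J_i=\{j : P_{ij}>p_ip_j/2\}$. If $p_i=0$, then $J_i$ is empty. If $p_i>0$, then $i \in J_i$, and the identity $\sum_jP_{ij}^2=p_i^2$ shows that $\sum_{j \in J_i}p_j^2 \le 4$. We claim that for every $i$,
\begin{equation} \label{eq:lower}
\sum_{j \notin J_i}p_jH_{ij} \ge \frac{c}{2}\,\delta_i.
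\end{equation}
The index $j=i$ either is absent from this sum or has $p_j=0$. Thus Lemma~\ref{lemma:straight}(3) gives
\[
\frac1s\sum_{j \notin J_i}p_jH_{ij} \ge \sum_jp_jc_{ij}-\sum_{j \in J_i}p_jc_{ij}-8n\sum_jp_jc_{ij}^2.
\]
By \eqref{eq:cij}, \eqref{eq:spread}, and \eqref{eq:isotropic}, the first term on the right is at least $\big(c\sqrt{n}-O(n^{7/16})\big)\delta_i$. By the Cauchy-Schwarz inequality and Lemma~\ref{lemma:straight}(2), the second is $O(\delta_i)$. By the same lemma and \eqref{eq:pbounds}, the third is $O(n^{13/16}\delta_i^2)$, which is $O(n^{5/16}\delta_i)$ because $\delta_i \le \lambda s$. This proves \eqref{eq:lower}.

It follows from \eqref{eq:kato} and \eqref{eq:lower} that
\[
\tr(P\mathbf{K}) \ge \frac12\sum_ip_i\sum_{j \notin J_i}p_jH_{ij} \ge \frac{c}{4}\sum_ip_i\delta_i.
\]
For large $n$, this is compatible with the first estimate in \eqref{eq:upper} only if $\sum_ip_i\delta_i=0$. Thus $\delta_i=0$ whenever $p_i>0$.

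The same estimate now gives $\tr(P\mathbf{K})=0$. Then $p\T\mathbf{K}p=0$ by \eqref{eq:kato}, and so $\mathbf{K}p=0$. If $p_i=0$, the $i$th coordinate of this equation says that $\sum_jp_jH_{ij}=0$, and \eqref{eq:lower} shows that $\delta_i=0$ in this case too. \qed

\subsection{Proof of Theorem~\ref{theorem:main}}

Suppose $\cC$ has $N \ge n^2+(3/2+\varepsilon)n$ points and maximal inner product at most $s$. Apply Proposition~\ref{prop:count} with $\varepsilon'=\min(\varepsilon/4,1/8)$ in place of $\varepsilon$. Since $L+B=(N+B)/2$, it gives $B/2 \le n/4+\varepsilon'(B+n)$, and hence $B \le n$. Therefore
\[
L=N-(L+B) \ge N-\frac{n(n+2)}{2}-\frac{\varepsilon n}{2} \ge D+\frac{\varepsilon n}{2}.
\]
By Proposition~\ref{prop:rigid}, all $L$ pairs are antipodal, which proves the second assertion of the theorem.

The first assertion now follows as in the proof of the orthoplex bound \cite{CHS96}. Write the pairs as $\{\pm x_i\}$. The $L \ge D+2$ matrices $Q_{x_i}$ lie in a space of dimension $D$, so they cannot have pairwise negative inner products. Thus $|\ip{x_i}{x_j}| \ge s$ for some $i \ne j$. Because both $x_j$ and $-x_j$ are in $\cC$, the maximal inner product of $\cC$ is at least $s$. \qed

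\section{Open problems} \label{sec:open}

Theorem~\ref{theorem:main} falls short of the exact analogue of the orthoplex bound, which we have not been able to prove.

\begin{conjecture} \label{conj:orthoplex}
If $n$ is sufficiently large and $N>n(n+1)$, then $\alpha(n,N) \ge 1/\sqrt{n}$.
\end{conjecture}

This conjecture would allow $n-1$ deletions in Corollary~\ref{cor:kerdock}, about twice as many as we obtain. Some condition on $n$ is needed, because the optimal $13$-point code in $\R^3$ has maximal inner product less than $1/\sqrt{3}$. The threshold $n(n+1)$ is suggested by the codes with $56$ points in $\R^7$ and $552$ points in $\R^{23}$, whose maximal inner products are $1/\sqrt{n+2}$. (All three codes appear in \cite[Table~1.1]{CdLL24}.)

The factor of two is not lost in Proposition~\ref{prop:count}, since $L+B=n(n+2)/2$ for every subset of the Kerdock spherical code that meets each antipodal pair. It is lost in Section~\ref{sec:rigidity}, where the unpaired points are ignored. Two such points may have inner product less than $-s$, so they cannot simply be completed to antipodal pairs.

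When $n$ is a power of $4$, Theorem~\ref{theorem:half} leaves room for a much longer plateau. We do not know whether $\alpha(n,N)=1/\sqrt{n}$ throughout the range $(1/2+\varepsilon)n^2 \le N \le n(n+2)$ for large $n$.

Finally, the value of $n_0$ given by our proofs is effective but very large, so our results do not recover those of \cite{CdLL24} in dimensions up to $1024$. They also do not address two questions raised there: whether three-point bounds are sharp for every Kerdock spherical code of dimension at least $16$, and whether these codes are universally optimal beyond dimension $16$.

\end{document}
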